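\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\df}{def}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newenvironment{proofclaim}{\begin{proof}[Proof of the claim]}{\end{proof}}
\numberwithin{equation}{section}

\begin{document}
\title{Maximum matchings and colour-bias in sparse random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a random $k$-uniform hypergraph whose average degree $d$ is at least a large constant, every induced subgraph of minimum degree at least $\eps d$ has a matching that misses fewer than $k$ of its vertices. Under any edge-colouring, this matching can be chosen with asymptotically optimal colour-bias. As a consequence, we obtain a Karp--Sipser formula for the matching number in every uniformity and at every large constant average degree.
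\end{abstract}
\maketitle

\section{Introduction}

How large is a maximum matching of a random hypergraph, and how many of its edges can be made to share a colour once an adversary has coloured the hypergraph? The first question is among the oldest on random structures, and the second belongs to the discrepancy theory initiated by Erd\H{o}s. We answer both when the average degree is at least a large constant.

For graphs, both questions are well understood. Erd\H{o}s and R\'enyi~\cite{ER} showed that perfect matchings appear at average degree $\log n$, and Karp and Sipser~\cite{KS} found the asymptotic matching number at every constant average degree. Gishboliner, Krivelevich and Michaeli~\cite{GKM} determined the optimal colour-bias of Hamilton cycles and perfect matchings in random graphs.

We now turn to $k$-uniform hypergraphs, or \emph{$k$-graphs}. We write $\delta_1(H)$ for the minimum vertex degree of a $k$-graph $H$, and $\nu(H)$ for the size of its largest matching. A matching is \emph{near-perfect} if it misses fewer than $k$ vertices, so it is perfect when $k$ divides the order. The random $k$-graph $H_k(n,p)$ has vertex set $V=[n]$ and contains each $k$-set independently with probability $p$. Throughout,
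\[d:=p\tbinom{n-1}{k-1}\]
is its expected degree, and \emph{w.h.p.} means with probability tending to $1$ as $n\to\infty$.

Shamir's problem asks when $H_k(n,p)$ has a perfect matching, given that $k\mid n$. Johansson, Kahn and Vu~\cite{JKV} proved that $d\ge C\log n$ suffices (see also~\cite{FKNP}), and Kahn~\cite{Kahn1,Kahn2} sharpened this to $d-\log n\to\infty$. Much less is known at constant degree. Cooper, Frieze, Molloy and Reed~\cite{CFMR} treated random regular hypergraphs by the second moment method. Lucibello and Ricci-Tersenghi~\cite{LR} extended the analysis of Karp and Sipser to $d<\ee/(k-1)$ and studied larger $d$ by the non-rigorous cavity method. To our knowledge, the limit of $\nu(H_k(n,p))/n$ has not been determined for any $k\ge3$ and large constant $d$.

A perfect matching of an $r$-edge-coloured $k$-graph has \emph{colour-bias} if some colour appears on $n/(kr)+\Omega(n)$ of its edges. In the complete $k$-graph one can reach $n/(k+r-1)-O(1)$ edges of one colour, by a theorem of Alon, Frankl and Lov\'asz~\cite{AFL}. H\`an, Lang, Marciano, Pavez-Sign\'e, Sanhueza-Matamala, Treglown and Z\'arate-Guer\'en~\cite{HLM} determined the minimum degree that forces colour-bias, in terms of the uncoloured threshold. They also found colour-bias perfect matchings in $H_k(n,p)$ for $d\ge Cn^{k/2}$ and asked for the true threshold. Gishboliner, Glock and Sgueglia~\cite{GGS} asked whether, for two colours, the Alon--Frankl--Lov\'asz bound is asymptotically attained once $d\ge C\log n$. This is known when the colouring is fixed before the hypergraph is sampled~\cite{GGMS}. For arbitrary colourings, Keevash and Michaeli~\cite{KM} recently proved it for $d\ge Cn\log n$.

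\subsection*{Results}

Our main theorem shows that the logarithm in these problems is needed only to rule out vertices of small degree. It holds from constant average degree onwards, and for all induced subgraphs at once.

\begin{theorem}\label{thm:main}
For $k\ge2$, $r\ge1$ and $\eps>0$ there is $d_0$ such that, whenever $d=d(n)\ge d_0$, w.h.p.\ $H\sim H_k(n,p)$ has the following property. If $U\subseteq V$ satisfies $\delta_1(H[U])\ge\eps d$, then in every $r$-edge-colouring $H[U]$ has a near-perfect matching with at least
\[\Big(\frac1{k+r-1}-\eps\Big)|U|\]
edges of one colour.
\end{theorem}

The constant $1/(k+r-1)$ is optimal. Indeed, take disjoint sets $U_1,\dots,U_{r-1}\subseteq U$ of size $\lceil |U|/(k+r-1)\rceil$. Colour an edge by the least $i$ for which it meets $U_i$, and by $r$ if there is no such $i$. No monochromatic matching is then larger than $\lceil |U|/(k+r-1)\rceil$.

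The uncoloured case $r=1$ already has several consequences. It gives a near-perfect matching in the $s$-core of $H$ for every $s\ge\eps d$. With $U=V$ and $d\ge(1+\gamma)\log n$ for a fixed $\gamma>0$, it recovers the theorems of~\cite{JKV} and~\cite{Kahn1}, neither of which is used in its proof.

It also shows that all obstructions to large matchings, apart from divisibility, lie in a small set. For $X\subseteq V$, let $\df(X)$ be the least number of vertices of $X$ missed by a matching of $H$. Clearly $k\nu(H)\le n-\df(X)$.

\begin{theorem}\label{thm:max}
For $k\ge2$, $r\ge1$ and $\eps>0$ there is $d_0$ such that, whenever $d=d(n)\ge d_0$, w.h.p.\ $H\sim H_k(n,p)$ satisfies the following.
\begin{enumerate}[label=\upshape(\roman*)]
\item There is a set $X$ of at most $n/d$ vertices with $\nu(H)=\lfloor (n-\df(X))/k\rfloor$.
\item In every $r$-edge-colouring of $H$, some maximum matching of $H$ has at least $n/(k+r-1)-\eps n$ edges of one colour.
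\end{enumerate}
\end{theorem}

The set $X$ is explicit, which lets us compute the matching number. Define random variables $\xi_t$ with values in $\{1-k,\dots,1\}$ by
\begin{equation}\label{eq:rde}
\xi_0:=0,\qquad \xi_{t+1}:=\min\{1,-S_1,\dots,-S_N\}.
\end{equation}
Here $N$ is Poisson with mean $d$, each $S_i$ is a sum of $k-1$ copies of $\xi_t$, and all these variables are independent. We write $x^+:=\max\{x,0\}$.

\begin{theorem}\label{thm:KS}
For $k\ge2$ there is $d_0$ such that the following holds for every fixed $d\ge d_0$. The variables $\xi_t$ converge in distribution to a variable $\xi$, and $\nu(H_k(n,p))/n$ converges in probability to $(1-u_k(d))/k$, where
\[u_k(d):=\EE\,\xi+\frac{(k-1)d}{k}\,\EE\big(\xi^{(1)}+\dots+\xi^{(k)}\big)^+\]
and the $\xi^{(i)}$ are independent copies of $\xi$.
\end{theorem}

By~\eqref{eq:rde}, the law of $\xi$ solves the $k$ equations
\[\PP(\xi>-i)=\exp\big(-d\,\PP(\xi^{(1)}+\dots+\xi^{(k-1)}\ge i)\big),\qquad 0\le i\le k-1.\]
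For $k=2$, put $x=d\,\PP(\xi=1)$ and $y=d\,\PP(\xi\ge0)$. Then $x=d\ee^{-y}$, $y=d\ee^{-x}$ and $u_2(d)=(x+y+xy)/d-1$, which is the formula of Karp and Sipser.

Finally, Theorem~\ref{thm:max}(ii) and Kahn's theorem~\cite{Kahn2} answer the questions from~\cite{GGS,HLM}.

\begin{corollary}
If $k\mid n$ and $d-\log n\to\infty$, then w.h.p.\ every $r$-edge-colouring of $H_k(n,p)$ admits a perfect matching with at least $n/(k+r-1)-o(n)$ edges of one colour.
\end{corollary}

This is sharp, because w.h.p.\ there are isolated vertices when $d-\log n\to-\infty$.

Section~\ref{sec:key} contains our key lemma, which completes arbitrary matchings to near-perfect ones. Theorems~\ref{thm:main} and~\ref{thm:max} are deduced in Section~\ref{sec:main}, and Theorem~\ref{thm:KS} in Section~\ref{sec:KS}. Section~\ref{sec:conc} gives a further application and some open problems.

\section{Absorbers from many perfect matchings}\label{sec:key}

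The aim of this section is the following statement, which does not involve colours.

\begin{lemma}[Key Lemma]\label{lem:key}
For $k\ge2$ and $\eps>0$ there is $d_0$ such that, whenever $d\ge d_0$, w.h.p.\ $H\sim H_k(n,p)$ has the following property. Let $U\subseteq V$ satisfy $\delta_1(H[U])\ge\eps d$, and let $M$ be a family of disjoint $k$-subsets of $U$. Then $H[U]\cup M$ has a near-perfect matching that contains all but at most $\eps|U|$ members of $M$.
\end{lemma}

Our absorber is any large set $W$ that spans many perfect matchings. We show that a positive proportion of all its $k$-subsets, whether edges or not, can be deleted with little harm to this property. Uncovered vertices can therefore usually be matched into $W$. When this fails, we cover them by other means, at the price of uncovering a few vertices of $W$. A union bound shows that failures are rare enough for the procedure to finish.

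We identify a $k$-graph with its edge set, and $F-T$ denotes $F$ with the \emph{vertices} of $T$ deleted. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and $k$. We assume that $\eps\le1$ and that $n$ is large. A binomial variable $Z$ of mean $\mu$ satisfies, for $s>0$,
\begin{equation}\label{eq:chernoff}
\PP(Z\ge s)\le(\ee\mu/s)^s,\qquad \PP(Z\ge2\mu+s)\le\ee^{-s},\qquad \PP(Z\le\mu-s)\le\ee^{-s^2/(2\mu)}.
\end{equation}

\begin{observation}\label{obs:size}
Let $\alpha:=(\eps/\ee)^2$ and $1/d\ll\eps$. W.h.p.\ every non-empty set $U$ with $\delta_1(H[U])\ge\eps d$ has at least $\alpha n$ vertices.
\end{observation}

\begin{proof}
Such a set of size $u$ spans at least $\eps du/k$ edges, while the expected number is at most $du^2/(kn)$. By~\eqref{eq:chernoff}, the probability of a counterexample is at most
\[\sum_{1\le u\le\alpha n}(\ee n/u)^u(u/n)^{\eps du/(2k)}\le\sum_{1\le u\le\alpha n}(u/n)^u=o(1).\qedhere\]
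\end{proof}

Let $\Phi(F)$ be the number of perfect matchings of $F$. For $W\subseteq V$, put
\[\phi(W):=\Phi(H[W])/d^{|W|/k}.\]
The next lemma is the heart of the proof. The study of the counts $\Phi(H-T)$ goes back to~\cite{JKV}. We combine it with planting, as in~\cite{MNSZ}, and with a union bound over sparse subgraphs, as used for Hamilton cycles by Lee and Sudakov~\cite{LS}.

\begin{lemma}\label{lem:remove}
Let $1/d\ll\eta\ll\alpha$. W.h.p.\ every $W\subseteq V$ with $|W|\ge\alpha n$ and $\phi(W)\ge\ee^{-2kn}$ contains at least $\eta n^k$ sets $T$ of size $k$ with $\phi(W\sm T)\ge\eta\,\phi(W)$.
\end{lemma}

\begin{proof}
Set
\[f:=\lfloor\sqrt d\rfloor n,\qquad c_0:=\ee^{-2k^2/\alpha},\qquad c_1:=\Big(\frac{c_0\alpha}{8\ee k}\Big)^2,\qquad c_2:=\frac{c_0c_1\alpha}{16\ee k}.\]
For a $k$-graph $F$ on a set $W$ of size $kj$, define
\[\mathcal B(F):=\Big\{T\in\tbinom Wk:\ \Phi(F-T)\ge\tfrac{j}{2f}\,\Phi(F)\Big\}.\]
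W.h.p.\ $|H|\le dn$, and for every such $W$ and every $F\subseteq H[W]$ with $f-1$ edges,
\begin{equation}\label{eq:sample}
|\mathcal B(F)\cap(H\sm F)|\le2p|\mathcal B(F)|+c_2dn.
\end{equation}
Indeed, for fixed $W$ and $F$, the left side is binomial and independent of the event $F\subseteq H$. So~\eqref{eq:sample} fails with conditional probability at most $\ee^{-c_2dn}$. The expected number of pairs $(W,F)$ with $F\subseteq H$ is at most $2^n(\ee d)^f=o(\ee^{c_2dn})$.

Fix $H$ with these properties and $W$ as in the statement. Write $G:=H[W]$, $g:=|G|$ and $j:=|W|/k$. Then $(c_0d)^j\le\Phi(G)\le(\ee g/j)^j$. Hence $c_0dj/\ee\le g\le dn$ and $2j\le f\le g/2$.

Choose a uniformly random perfect matching $P$ of $G$. Add uniformly random new edges of $G$, one at a time, until there are $f$ edges. Call the result $F^+$, let $e$ be the last edge added, and put $F:=F^+\sm\{e\}$. Each of $F$ and $F^+$ takes any possible value with probability proportional to the number of perfect matchings of that value.

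\begin{claim}\label{cl:heavy}
$\PP(e\in\mathcal B(F))\ge c_1/4$.
\end{claim}

\begin{proofclaim}
The average of $\Phi$ over the spanning $f$-edge subgraphs of $G$ is at least $\Phi(G)((f-j)/g)^j\ge(c_0f/(2n))^j$. The probability that $\Phi(F^+)$ is below half of this average is at most $1/2$. So with probability at least $1/2$,
\begin{equation}\label{eq:many}
\Phi(F^+)\ge(c_0f/(4n))^j.
\end{equation}
Suppose that~\eqref{eq:many} holds. Call an edge of $F^+$ \emph{heavy} if it lies in $\mathcal B(F^+)$, and let $\theta f$ be the number of heavy edges. Any other edge lies in a uniformly random perfect matching of $F^+$ with probability less than $j/(2f)$. That matching therefore has at least $j/2$ heavy edges on average, and in particular $\theta>0$.

Give heavy edges weight $1/\theta$ and all other edges weight $1$, so that the total weight is at most $2f$. Sum the product of the edge weights over all perfect matchings of $F^+$. By Jensen's inequality,
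\[\Phi(F^+)\,\theta^{-j/2}\le(2f)^j/j!\le(2\ee f/j)^j.\]
With~\eqref{eq:many}, this gives $\theta\ge c_1$.

Given $P$ and $F^+$, the edge $e$ is uniform in $F^+\sm P$. So $e$ is heavy with probability at least $\frac12(c_1-j/f)\ge c_1/4$. In that case $e\in\mathcal B(F)$, because $F-e=F^+-e$ and $\Phi(F)\le\Phi(F^+)$.
\end{proofclaim}

Given $F$, the edge $e$ is uniform in $G\sm F$. Claim~\ref{cl:heavy} thus shows that $\EE|\mathcal B(F)\cap(G\sm F)|\ge c_1g/8\ge2c_2dn$. By~\eqref{eq:sample},
\[\EE|\mathcal B(F)|\ge c_2dn/(2p)\ge c_2\tbinom nk.\]
Hence at least $\frac{c_2}2\binom nk$ sets $T$ satisfy $\PP(T\in\mathcal B(F))\ge c_2/2$. For each of them, the law of $F$ gives
\[\frac{c_2}2\cdot\frac j{2f}\le\EE\,\frac{\Phi(F-T)}{\Phi(F)}\le\frac{\Phi(G-T)\binom{g-j+1}{f-j}}{\Phi(G)\binom{g-j}{f-j-1}}\le\frac{\Phi(G-T)}{\Phi(G)}\cdot\frac{2dn}f.\]
Therefore $\phi(W\sm T)/\phi(W)=d\,\Phi(G-T)/\Phi(G)\ge c_2\alpha/(8k)\ge\eta$.
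\end{proof}

To deal with failures, we must be able to cover prescribed vertices without destroying the minimum degree. For $Y\subseteq V$, let $\Gamma(Y)$ be the union of $Y$ and all edges that meet $Y$. For $J\subseteq V$, let $\deg(v;J)$ count the edges $e\ni v$ for which $e\sm\{v\}$ meets $J$.

Given $c>0$, call $y\in Y$ \emph{crowded in $Y$} if $\deg(y;\Gamma(Y\sm\{y\}))\ge cd$. The \emph{closure} $\overline Y$ is obtained from $Y$ by adding, for as long as possible, a new vertex that is crowded in the enlarged set. Thus $\deg(v;\Gamma(\overline Y))<cd$ for all $v\notin\overline Y$. Finally, put $B(R):=\{v\in V:\deg(v;R)\ge cd\}$.

\begin{lemma}\label{lem:exp}
Let $1/d\ll\sigma\ll\beta\ll c\le1$ and $d\le\log^2n$. W.h.p.\ the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item Every pair of vertices lies in at most two edges.
\item If $|Y|\le\beta n/d$, then at most $|Y|/2$ vertices are crowded in $Y$.
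\item If $|Y|\le\beta n/(3d)$, then $|\overline Y|\le2|Y|$.
\item If $|R|\le\sigma n$, then $|B(R)|\le\beta n/(4d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pair of vertices lies in at most $kd/n$ edges in expectation. So (i) fails with probability at most $n^2(kd/n)^3=o(1)$.

For (ii), fix $Y=\{y_1,\dots,y_s\}$ and put $x:=sd/n\le\beta$. By~\eqref{eq:chernoff}, the probability that at least $\sqrt x\,n$ edges meet $Y$ is at most $x^{sd/4}$. Outside this event, $|\Gamma(Y)|\le2k\sqrt x\,n$.

Expose the edges at $y_1,\dots,y_s$ in turn. Let $Z_i$ count the edges first exposed at step $i$ that have a vertex other than $y_i$ in $J_i:=Y\cup\Gamma(\{y_1,\dots,y_{i-1}\})$. If $|J_i|>2k\sqrt x\,n$, set $Z_i:=0$ instead. Then $\sum_iZ_i$ is dominated by a binomial variable of mean at most $2k^2\sqrt x\,sd$, so
\[\PP\Big(\sum_iZ_i\ge\frac{csd}{4k}\Big)\le\Big(\frac{8\ee k^3\sqrt x}c\Big)^{csd/(4k)}\le x^{csd/(16k)}.\]
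Suppose that neither of these events occurs. Each edge counted in $\sum_i\deg(y_i;\Gamma(\{y_1,\dots,y_{i-1}\}))$ is counted there at most $k$ times, and it is counted by $Z_h$, where $y_h$ is its first vertex in $Y$. So this sum is less than $csd/4$. Arguing in the same way for the reverse order, we find that $\sum_{y\in Y}\deg(y;\Gamma(Y\sm\{y\}))<csd/2$, except with probability $3x^{csd/(16k)}$. There are at most $(\ee d/x)^s$ sets of size $s$. Hence (ii) fails with probability at most $3\sum_{1\le s\le\beta n/d}(sd/n)^s=o(1)$.

Every vertex added in forming $\overline Y$ stays crowded afterwards. By (ii), the set cannot reach size $2|Y|+1$, which proves (iii).

For (iv), let $|Y|=s:=\lceil\beta n/(4d)\rceil$. If $Y\subseteq B(R)$, then at least $csd/k$ edges contain a vertex of $Y$ and a different vertex of $R$. The expected number of such edges is at most $k\sigma sd$. So this happens with probability at most $(\ee k^2\sigma/c)^{csd/k}\le5^{-n}$, and there are at most $4^n$ pairs $(R,Y)$.
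\end{proof}

Consider the following \emph{covering game} on $H[U]$, in the spirit of the online matchings of Feldman, Friedman and Pippenger~\cite{FFP}. A set $R$ is initially empty. In each turn, an opponent adds at most $k^2$ vertices of $U$ to $R$ and then \emph{requests} a set $S\subseteq U\sm R$ of at most $k$ vertices. We must \emph{reply} with a matching $N$ of $H[U\sm R]$ that covers $S$, after which $V(N)$ is added to $R$.

\begin{lemma}\label{lem:game}
Let $1/d\ll\rho\ll\eps$ and $d\le\log^2n$. W.h.p., for every $U$ with $\delta_1(H[U])\ge\eps d$, we have a deterministic strategy that survives $\lfloor\rho n\rfloor$ turns. If $m$ vertices have been requested so far, then its replies contain at most $2m+n/d$ edges in total.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:exp} with $c:=\eps/4$ and $\rho\ll\sigma\ll\beta\ll c$. After each turn we maintain the stated bound and the inequality $\delta_1(H[U\sm R])\ge2cd$. When we are about to reply, we then have $|R|\le3k^2\rho n+kn/d\le\sigma n$. By (i), we also have $\delta_1(H[U\sm R])\ge2cd-2k^2\ge cd$.

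Put
\[B':=B(R)\cap(U\sm R),\qquad X:=\overline{S\cup B'},\qquad Y:=X\cap(U\sm R).\]
By (iii) and (iv), $|Y|\le2|S|+2|B'|\le\beta n/d$. Repeatedly removing an uncrowded vertex, as (ii) allows, we can order $Y$ as $y_1,\dots,y_s$ with $\deg(y_i;\Gamma(\{y_1,\dots,y_{i-1}\}))<cd$ for all $i$. Go through this list. If $y_i$ is not yet covered, choose an edge $e\ni y_i$ of $H[U\sm R]$ such that $e\sm\{y_i\}$ avoids $\Gamma(\{y_1,\dots,y_{i-1}\})$. This edge is disjoint from those chosen earlier. We obtain a matching $N$ with $|N|\le|Y|$ and $Y\subseteq V(N)\subseteq\Gamma(X)$, and this is our reply.

A vertex of $U\sm(R\cup V(N))$ lies outside $B(R)$ and outside $X$. So fewer than $2cd$ of its edges meet $R\cup V(N)$, and the degree condition is restored. The sets $B'$ from different turns are disjoint, and all of them lie in the current set $B(R)$. Hence the replies have at most $2m+2|B(R)|\le2m+n/d$ edges in total.
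\end{proof}

We can now run the absorbing procedure. One random $k$-graph supplies the absorber and the replies, while an independent one matches vertices into the absorber.

\begin{lemma}\label{lem:two}
Let $1/d\ll\eps$ and $d\le\log^2n$, and let $H_0,H_1\sim H_k(n,p)$ be independent. W.h.p., for every $U$ with $\delta_1(H_0[U])\ge\eps d$, there is a near-perfect matching of $(H_0\cup H_1)[U]$.
\end{lemma}

\begin{proof}
Let $\alpha:=(\eps/\ee)^2$ and $1/d\ll\delta\ll\eta,\rho\ll\eps$. In this proof, $\phi$ and degrees refer to $H_0$. W.h.p.\ $H_0$ satisfies Observation~\ref{obs:size}, Lemma~\ref{lem:remove} with $\alpha/2$, and Lemma~\ref{lem:game}. By~\eqref{eq:chernoff}, w.h.p.\ its degrees sum to at most $2dn$, and every set of $s\ge\delta n$ vertices spans at least $\frac p2\binom sk$ of its edges. Fix such an $H_0$ and a non-empty set $U$ as in the statement.

\begin{claim}\label{cl:start}
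There is $W_0\subseteq U$ with $|U\sm W_0|\le\delta n$ and $\phi(W_0)\ge\ee^{-kn}$.
\end{claim}

\begin{proofclaim}
Let $j:=\lceil(|U|-\delta n)/k\rceil$. Choosing edges one by one shows that the number of $j$-edge matchings in $H_0[U]$ is at least
\[\frac1{j!}\prod_{i=0}^{j-1}\frac p2\binom{|U|-ki}k=\binom{|U|}{kj}\prod_{i=1}^j\frac p2\binom{ki-1}{k-1}.\]
We have $p\binom{ki-1}{k-1}\ge d(i/n)^{k-1}$ and $j!/n^j\ge\ee^{-n}$. So some set of $kj$ vertices is the vertex set of at least $2^{-j}d^j\ee^{-(k-1)n}\ge d^j\ee^{-kn}$ of these matchings.
\end{proofclaim}

We maintain disjoint sets $W,R\subseteq U$, where $R$ is the vertex set of a matching of $H_0\cup H_1$. Initially $W=W_0$ and $R=\emptyset$. The vertices of $U\sm(W\cup R)$ are called \emph{holes}. A tuple $(Z_1,\dots,Z_k)$ of disjoint $(k-1)$-subsets of $W$ is \emph{good} if
\[\phi\big(W\sm(Z_1\cup\dots\cup Z_k)\big)\ge\eta^{k-1}\phi(W).\]
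In each round, we take the $k$ smallest holes $x_1<\dots<x_k$ and play one turn of the covering game on $H_0[U]$, as follows. Ties are broken by a fixed order.
\begin{enumerate}
\item If some good tuple has $Z_i\cup\{x_i\}\in H_1$ for all $i$, choose one such tuple. Move the $k^2$ vertices of these edges to $R$, deleting the $Z_i$ from $W$, and request $S=\emptyset$. Otherwise the round \emph{fails}, and we request $S=\{x_1,\dots,x_k\}$.
\item Add to $R$ the vertices of the reply given by Lemma~\ref{lem:game}.
\item While there is a vertex $z\in W\cap R$, delete from $W$ an edge $e\ni z$ of $H_0[W]$ that maximises $\phi(W\sm e)$.
\end{enumerate}
We \emph{abort} as soon as $\lceil\delta n\rceil$ rounds have failed. Otherwise we stop when fewer than $k$ holes remain.

The \emph{record} of a run lists, for each round, the chosen tuple or the fact that the round failed. Since $H_0$ and $U$ are fixed, the record determines the whole run. In particular, we can follow a hypothetical record without looking at $H_1$.

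\begin{claim}\label{cl:run}
Along any record, all steps can be carried out, there are at most $4k^2\delta n$ rounds, and we always have $|W|\ge3\alpha n/4$ and $\phi(W)\ge\ee^{-(k+1)n}$.
\end{claim}

\begin{proofclaim}
Consider any moment of the run. The replies so far have at most $2k\lceil\delta n\rceil+n/d\le3k\delta n$ edges, so step (3) has deleted at most $3k^3\delta n$ vertices from $W$. Hence at most $4k^3\delta n$ vertices have ever been holes. Each round covers at least $k$ of them, so there have been at most $4k^2\delta n<\rho n-1$ rounds. It also follows that $|U\sm W|\le4k^4\delta n\le\alpha n/4$.

The deletions in step (1) have multiplied $\phi(W)$ by at least $\eta^{4k^3\delta n}\ge\ee^{-n/4}$. Every perfect matching of $H_0[W]$ covers $z$, so a deletion in step (3) multiplies $\phi(W)$ by at least $d/\deg(z)\ge\exp(-\deg(z)/(\ee d))$. No vertex plays the role of $z$ twice, and so these factors have product at least $\ee^{-2n/\ee}$. As $1/4+2/\ee<1$, Claim~\ref{cl:start} gives the bound on $\phi(W)$. In particular, $H_0[W]$ has a perfect matching and the game can continue, so the next step is possible.
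\end{proofclaim}

If the run does not abort, then the matching on $R$ and a perfect matching of $H_0[W]$ form the required matching. It remains to bound the probability of aborting. Put $\eta':=\eta^{k-1}/(k^2)!$ and $q:=k\exp(-2^{-k}\eta'd)<1$.

\begin{claim}\label{cl:fail}
Fix a record and one of its rounds. The probability, over $H_1$, that no good tuple has $Z_i\cup\{x_i\}\in H_1$ for all $i$ is at most $q$.
\end{claim}

\begin{proofclaim}
By Claim~\ref{cl:run}, we may apply Lemma~\ref{lem:remove} $k-1$ times in succession, starting from $W$. This gives at least $(\eta n^k)^{k-1}$ sequences of $k-1$ disjoint $k$-sets whose deletion multiplies $\phi(W)$ by at least $\eta^{k-1}$. Each union of such a sequence arises at most $(k^2)!$ times and can be split into a good tuple. So the good tuples have density at least $\eta'$ in $\binom V{k-1}^k$.

Suppose that $Z_1,\dots,Z_{i-1}$ have been chosen, and that their good completions have density at least $2^{1-i}\eta'$. By averaging, at least $2^{-i}\eta'\binom n{k-1}$ choices of $Z_i$ leave density at least $2^{-i}\eta'$. All these sets lie in $W$. Expose the edges of $H_1$ that consist of $x_i$ and $k-1$ vertices of $W$. One of them provides such a choice, except with probability $\exp(-2^{-k}\eta'd)$. Summing over $i\in[k]$ proves the claim.
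\end{proofclaim}

For a fixed record to occur, $H_1$ must satisfy one event for each round. This event has probability $p^k$ if a tuple is recorded, and at most $q$ if a failure is recorded. It depends only on the $k$-sets $Z\cup\{x_i\}$ with $Z\subseteq W$. These $k$-sets avoid $R$ before the round and meet $R$ after it. So different rounds concern different $k$-sets, and the events are independent.

In each round there are at most $\binom{n-1}{k-1}^k=(d/p)^k$ tuples to record. Summing over all $U$ and all aborting records, the probability that some run aborts is at most
\[2^n\cdot n(1+d^k)^n\,q^{\delta n}=o(1),\]
because $\delta\log(1/q)$ grows linearly in $d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Suppose first that $d\le\log^2n$. Let $\alpha:=(\eps/\ee)^2$ and $1/d\ll\theta\ll\eps',\rho\ll\eps$. Couple $H$ with independent $H_0,H_1\sim H_k(n,p/2)$ so that $H_0\cup H_1\subseteq H$. We may assume that $H$ satisfies Observation~\ref{obs:size} and Lemma~\ref{lem:game}, and that $(H_0,H_1)$ satisfies Lemma~\ref{lem:two} with $\eps'$ and $d/2$.

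Call $v$ \emph{poor} for a set $A$ if fewer than $\eps'd$ edges $e\ni v$ of $H_0$ have $e\sm\{v\}\subseteq A$. W.h.p.\ every set $A$ of size at least $\eps\alpha n/4$ has fewer than $\theta n$ poor vertices. Indeed, let $|Y|=\lceil\theta n\rceil$. The number of edges of $H_0$ with one vertex in $Y$ and the others in $A\sm Y$ has mean at least $2\eps'd|Y|$. By~\eqref{eq:chernoff}, it is below $\eps'd|Y|$ with probability at most $5^{-n}$, and we take a union bound over $A$ and $Y$.

Given $U\neq\emptyset$ and $M$, choose $A\subseteq U$ of size $\lfloor\eps|U|/2\rfloor\ge\eps\alpha n/3$. Play the covering game on $H[U]$, where the opponent adds no vertices and in each turn requests one vertex of $U\sm R$ that is poor for $A\sm R$. During the first $\lceil\theta n\rceil$ turns we have $|R|\le k(2\lceil\theta n\rceil+n/d)\le\eps\alpha n/12$, so $|A\sm R|\ge\eps\alpha n/4$. Requested vertices stay poor as $R$ grows. So after fewer than $\theta n$ turns, no poor vertex remains in $U\sm R$.

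Let $M'$ consist of the members of $M$ that avoid $A\cup R$. Then $|M\sm M'|\le|A|+|R|\le\eps|U|$. The set $U':=U\sm(R\cup V(M'))$ contains $A\sm R$, so $\delta_1(H_0[U'])\ge\eps'd$. By Lemma~\ref{lem:two}, $H[U']$ has a near-perfect matching. Adding $M'$ and the replies finishes this case.

Now let $d>\log^2n$. Form $H'$ by keeping each edge of $H$ with probability $(\log^2n)/d$. Suppose that $H$ has a counterexample $(U,M)$, and fix one. By~\eqref{eq:chernoff}, with conditional probability $1-o(1)$ we have $\delta_1(H'[U])\ge\frac\eps2\log^2n$. Then $(U,M)$ is a counterexample for $H'$ and $\eps/2$. By the first case, $H'$ has a counterexample with probability $o(1)$, and hence so does $H$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

By the Key Lemma, it suffices to find a large monochromatic matching. For the whole of $H_k(n,p)$, this was done by Gishboliner, Glock, Michaeli and Sgueglia~\cite{GGMS}. To treat all induced subgraphs, we use the diagonal case of a theorem of Keevash and Michaeli. A $k$-graph is an \emph{$s$-connector} if, for any $k$ disjoint sets of at least $s$ vertices each, some edge meets all of them.

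\begin{theorem}[{\cite[Theorem 1.2]{KM}}]\label{thm:KM}
For $k\ge2$, $r\ge1$ and $\eta>0$ there is $\theta>0$ such that the following holds for integers $1\le s<\theta N$. Every $r$-edge-colouring of a $k$-uniform $s$-connector on $N$ vertices has a monochromatic matching of size at least $\lfloor(1-\eta)N/(k+r-1)\rfloor$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\theta$ from Theorem~\ref{thm:KM} for $\eta=\eps/4$, and $\alpha$ from Observation~\ref{obs:size}. Put $s:=\lceil\theta\alpha n/2\rceil$. For large $d$, the probability that $H$ is not an $s$-connector is at most $2^{kn}\exp(-ps^k)=o(1)$. So assume that $H$ is an $s$-connector and satisfies Observation~\ref{obs:size}, as well as Lemma~\ref{lem:key} with $\eps/2$.

Let $U\ne\emptyset$ satisfy $\delta_1(H[U])\ge\eps d$. Then $H[U]$ is an $s$-connector with $s<\theta|U|$. In any $r$-edge-colouring, it therefore has a monochromatic matching $M$ with at least $(1/(k+r-1)-\eps/2)|U|$ edges. By Lemma~\ref{lem:key}, some near-perfect matching of $H[U]$ contains all but at most $\eps|U|/2$ of them.
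\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Assume that $H$ satisfies Theorem~\ref{thm:main} with $\min\{\eps/2,1/4\}$. If $d>\log^2n$, then w.h.p.\ $\delta_1(H)\ge d/2$, and we take $X=\emptyset$. So let $d\le\log^2n$, and apply Lemma~\ref{lem:exp} with $c=1/4$.

Fix a set $Y$ of at most $n/d$ vertices and a family $T$ of at most $4|Y|$ sets of size $k$. The number of edges of $H\sm T$ that meet $Y$ is binomial with mean at least $0.9d|Y|$. By~\eqref{eq:chernoff},
\begin{equation}\label{eq:low}
\PP\big(\text{fewer than $d|Y|/2$ edges of $H\sm T$ meet $Y$}\big)\le\ee^{-d|Y|/12}.
\end{equation}
Let $L$ be the set of vertices of degree less than $d/2$. Taking $T=\emptyset$ and a union bound over the sets $Y$ of size $\lceil\beta n/(3d)\rceil$, we see that w.h.p.\ $|L|\le\beta n/(3d)$. Then $X:=\overline L$ has at most $\beta n/d$ vertices. By the definition of the closure,
\begin{equation}\label{eq:outside}
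\text{every $v\notin X$ lies in at least $d/4$ edges $e$ with $(e\sm\{v\})\cap\Gamma(X)=\emptyset$.}
\end{equation}

Let $M_0$ be a matching that misses exactly $\df(X)$ vertices of $X$ and all of whose edges meet $X$. Put $U:=V\sm(X\cup V(M_0))$. Then $|U|\ge(1-k/d)n$, and $\delta_1(H[U])\ge d/4$ by~\eqref{eq:outside}. The union of $M_0$ with any near-perfect matching of $H[U]$ has $\lfloor(n-\df(X))/k\rfloor$ edges, so it is a maximum matching of $H$. Both parts now follow from Theorem~\ref{thm:main}.
\end{proof}

\section{Computing the matching number}\label{sec:KS}

In this section we prove Theorem~\ref{thm:KS}. We split $\df(X)$ into contributions from small trees, much as Anastos and Frieze~\cite{AF} did for the longest cycle in a sparse random graph. Each tree is then evaluated by the recursion familiar from the cavity method (see~\cite{LR}).

Fix a large constant $d$, and keep the sets $L$ and $X$ from the last proof. Let $\mathcal E$ be the event that $H$ satisfies Lemma~\ref{lem:exp} with $c=1/4$ and that $|L|\le\beta n/(3d)$. This event holds w.h.p. Let $H_X$ be the $k$-graph on $\Gamma(X)$ formed by the edges that meet $X$. A \emph{cluster} is the intersection of $X$ with a component of $H_X$. Note that $\df(X)$ is the sum of $\df(C)$ over all clusters $C$. A $k$-graph is a \emph{tree} if its vertex--edge incidence graph is a tree.

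\begin{lemma}\label{lem:cluster}
For every vertex $v$ and every $s\ge1$, the probability that $\mathcal E$ holds and $v$ lies in a cluster of size $s$ is at most $2^{-s}$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal E$ holds and that $C\ni v$ is such a cluster, so $s\le\beta n/d$. Every vertex of $C\sm L$ is crowded in $X$. The vertices of $X$ responsible for this lie in the same component of $H_X$, so it is also crowded in $C$. By Lemma~\ref{lem:exp}(ii), there is a set $Y\subseteq C\cap L$ of size $\lceil s/2\rceil$. Moreover, $C$ becomes a connected graph when we join vertices at distance at most $2$ in $H$. So $C$ lies in a connected subgraph $T\subseteq H$ with $m\le2s$ edges.

To count the choices of $T$, explore it from $v$ by breadth-first search and note the number of new edges at each vertex. There are at most $2^{(k+1)m}$ such sequences of numbers, and at most $\binom{n-1}{k-1}$ choices for each edge. Given $T$, there are at most $2^{km+1}$ choices of $Y$. The event in~\eqref{eq:low} is independent of the event $T\subseteq H$. The probability in question is therefore at most
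\[\sum_{m=0}^{2s}2\big(2^{2k+1}d\big)^m\ee^{-sd/24}\le2^{-s}.\qedhere\]
\end{proof}

For $v\in e\in H$, define \emph{messages} by $\mu^0_{v\to e}:=0$ and
\begin{equation}\label{eq:msg}
\mu^{t+1}_{v\to e}:=\min\Big(\{1\}\cup\Big\{-\sum_{w\in f\sm\{v\}}\mu^t_{w\to f}:\ v\in f\in H,\ f\ne e\Big\}\Big).
\end{equation}
Define $\mu^{t+1}_v$ in the same way, but without the restriction $f\ne e$. For $t\ge1$, put
\[b_t(v):=\mu^t_v+\frac{k-1}k\sum_{e\ni v}\Big(\sum_{w\in e}\mu^t_{w\to e}\Big)^+.\]
These definitions do not refer to $X$, and $|b_t(v)|\le(k-1)(1+\deg v)$.

\begin{lemma}\label{lem:tree}
If $v\notin\Gamma(X)$, then $\mu^t_v=b_t(v)=0$. If a component $T$ of $H_X$ is a tree whose cluster $C$ has at most $s$ vertices, then for $t>2s$ the values $\mu_v^t$ with $v\in V(T)$ do not depend on $t$, and
\[\sum_{v\in V(T)}b_t(v)=\df(C).\]
\end{lemma}

\begin{proof}
We first show by induction on $t$ that the messages from $v$, including $\mu_v^t$, are at most $0$ if $v\notin X$, and equal to $0$ if $v\notin\Gamma(X)$. If $v\notin X$, then by~\eqref{eq:outside} at least two edges $f\ni v$ contribute the value $0$ to~\eqref{eq:msg}. An edge $f$ that avoids $X$ contributes a non-negative value, and if $v\notin\Gamma(X)$ then all edges at $v$ avoid $X$. This completes the induction. It follows that edges avoiding $X$ contribute nothing to the sum defining $b_t$, and the first assertion is proved.

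The same argument shows that, within $H_X$, we may restrict~\eqref{eq:msg} to the edges $f\in H_X$, provided that we replace the constant $1$ by $0$ when $v\notin X$.

For $F\subseteq T$, let $D(F)$ be the least number of vertices of $X\cap V(F)$ missed by a matching of $F$. Let $T_{v\to e}$ be the component of $v$ after the edge $e$ is removed from $T$, and put
\[\mu_{v\to e}:=D(T_{v\to e})-D(T_{v\to e}-v),\qquad \mu_v:=D(T)-D(T-v).\]
A matching either misses $v$ or covers it by one edge $f$. Since the subtrees at the vertices of these edges are disjoint, the numbers just defined satisfy the restricted recursion. Every edge of $T$ meets $C$, so paths in $T$ have at most $2s$ edges. By induction from the leaves, $\mu^t_{v\to e}=\mu_{v\to e}$ and $\mu^t_v=\mu_v$ for $t>2s$.

Root $T$ at a vertex $o$, and let $e(v)$ be the first edge on the path from $v\ne o$ to $o$. Deleting the vertices in order of their distance from $o$ gives
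\[\df(C)=D(T)=\mu_o+\sum_{v\ne o}\mu_{v\to e(v)}.\]
For $v\in e\in T$, the recursion gives
\[\mu_v=\min\Big\{\mu_{v\to e},\,-\sum_{w\in e\sm\{v\}}\mu_{w\to e}\Big\}=\mu_{v\to e}-\Big(\sum_{w\in e}\mu_{w\to e}\Big)^+.\]
Each edge equals $e(v)$ for exactly $k-1$ vertices $v$. Hence
\[\df(C)=\sum_{v\in V(T)}\mu_v+(k-1)\sum_{e\in T}\Big(\sum_{w\in e}\mu_{w\to e}\Big)^+=\sum_{v\in V(T)}b_t(v).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Fix $s$ and $t>2s$. Let $X_s$ be the union of the clusters that have more than $s$ vertices or whose component is not a tree. A component whose cluster has at most $s$ vertices has diameter at most $2s$, and the ball of radius $2s$ around a given vertex is w.h.p.\ a tree. So Lemma~\ref{lem:cluster} gives $\PP(\mathcal E\text{ and }u\in X_s)\le2^{-s}+o(1)$ for every vertex $u$. By Lemma~\ref{lem:tree},
\[\Big|\df(X)-\sum_{v\in V}b_t(v)\Big|\le Q_s:=\sum_{u\in X_s}\ \sum_{v\in\Gamma(\{u\})}k(1+\deg v).\]
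For each $u$, the second moment of the inner sum is bounded in terms of $k$ and $d$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:error}
\EE[Q_s\mathbf 1_{\mathcal E}]\le\big(O(2^{-s/2})+o(1)\big)n.
\end{equation}

It is standard that $H$ converges locally, in probability, to the random tree in which every vertex has a Poisson number of child edges with mean $d$. On that tree,~\eqref{eq:msg} is the recursion~\eqref{eq:rde}. Thus the empirical law of $\mu^t_v$ over the vertices tends to the law of $\xi_t$. Likewise, the empirical law of $(\mu^t_{w\to e})_{w\in e}$ over the $(1+o(1))dn/k$ edges tends to that of $k$ independent copies of $\xi_t$. Consequently, in probability,
\begin{equation}\label{eq:local}
\frac1n\sum_{v\in V}b_t(v)\longrightarrow\EE\,\xi_t+\frac{(k-1)d}k\,\EE\big(\xi_t^{(1)}+\dots+\xi_t^{(k)}\big)^+.
\end{equation}

If $t,t'>2s$, then Lemma~\ref{lem:tree} shows that $\mu^t_v=\mu_v^{t'}$ for all but at most $Q_s$ vertices. By~\eqref{eq:error}, the laws of $\xi_t$ and $\xi_{t'}$ are at total variation distance $O(2^{-s/2})$. So $\xi_t$ converges in distribution, and the right side of~\eqref{eq:local} tends to $u_k(d)$. Letting $s\to\infty$ in~\eqref{eq:error} and~\eqref{eq:local}, we conclude that $\df(X)/n\to u_k(d)$ in probability. Since w.h.p.\ $\nu(H)=\lfloor(n-\df(X))/k\rfloor$, the theorem follows.
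\end{proof}

\section{Conclusion}\label{sec:conc}

Once the average degree is a large constant, maximum matchings in random hypergraphs are governed by small clusters around the vertices of low degree. We close with one more consequence and some questions.

\subsection{Clique tilings}
Let $k\ge3$, fix a large $d$, and choose $q$ with $q^{\binom k2}\binom{n-1}{k-1}=d$. Riordan~\cite{Rio} (for $k\ge4$) and Heckel~\cite{Hec} (for $k=3$) couple $G(n,q)$ with a random $k$-graph of expected degree $d-o(1)$, so that w.h.p.\ each of its edges spans a clique. By comparing expectations, w.h.p.\ there are only $o(n)$ further copies of $K_k$. Changing $d$ by $o(1)$ also affects only $o(n)$ edges. Hence Theorem~\ref{thm:KS} shows that w.h.p.\ a largest $K_k$-tiling of $G(n,q)$ misses $(u_k(d)+o(1))n$ vertices.

\subsection{Smaller degrees}
Our value of $d_0$ is very large. For $k\ge3$, the calculations in~\cite{LR} predict replica symmetry breaking beyond $d=\ee/(k-1)$, so we do not expect the formula of Theorem~\ref{thm:KS} to hold for all $d$. It would be interesting to find the point from which it is valid. One may also ask how far the bound $\eps d$ in Theorem~\ref{thm:main} can be lowered as a function of $d$.

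\subsection{Switchers and algorithms}
The proofs in~\cite{HLM} use switchers of bounded size, each formed by two different matchings on one vertex set. For $k\ge3$ and fixed $d$, the expected number of sets of $kt$ vertices that span at least $2t$ edges is at most $(C(t/n)^{k-2})^t$, where $C=C(k,d)$. So w.h.p.\ every switcher has linear size, which explains why our absorber has to be global. It is also not constructive, since recognising a good tuple requires counting perfect matchings. Can a maximum matching of $H_k(n,p)$ be found w.h.p.\ in polynomial time when $d$ is a large constant?

\end{document}
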